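\documentclass[a4paper,12pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[top=3cm, bottom=2cm, left=1.5cm, right=1.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Dbb}{\mathbb{D}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Lbb}{\mathbb{L}}
\newcommand{\Sbb}{\mathbb{S}}
\newcommand{\Tbb}{\mathbb{T}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Mcal}{\mathcal{M}}
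\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\gen}{\mathsf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\;{\rm d}}
\newcommand{\de}{{\rm d}}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Liouv}{Liouv}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Conc}{Conc}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Keplerian shear on translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We extend the known criteria for Keplerian shear from bundles of tori to bundles of translation surfaces of any genus. In particular, the geodesic flow on every compact translation surface, and the billiard flow in every rational polygon, exhibit Keplerian shear. This proves a conjecture of Boshernitzan in the form stated by Thomine. The main step is to show that, away from an explicit toral factor, straight-line flows are mixing in measure with respect to the direction.
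\end{abstract}

Release a cloud of non-interacting particles, all with unit speed, in a polygonal room whose angles are rational multiples of $\pi$. Each particle only ever takes finitely many directions, so the phase space splits into invariant surfaces, and the motion is mixing on none of them~\cite{Katok}. If the room is a square, these surfaces are tori, and Fourier analysis shows that the cloud spreads evenly nonetheless: particles with nearby directions get out of step. In most other rooms the surfaces have higher genus. The corners shatter the wavefronts, and no Fourier basis follows the motion. We prove that the cloud still spreads evenly. The relevant notion was introduced by D.~Thomine~\cite{Thomine}.

\begin{definition}[Keplerian shear]
Let $(g_t)$ be a flow preserving a probability measure on a space $\Omega$, with invariant $\sigma$-algebra $\Ical$. It exhibits \emph{Keplerian shear} when $f \circ g_t \to \Ebb(f|\Ical)$ weakly as $t \to +\infty$, for every $f \in \Lbb^2(\Omega)$.
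\end{definition}

The main theorem of~\cite{Thomine} concerns flows given in charts by $g_t(m,p) = (m, p+tv(m))$ on $M \times \Tbb^d$, with $v$ of class $\Ccal^1$ and an absolutely continuous measure on $M$. It gives Keplerian shear when $\de \langle \xi, v \rangle \neq 0$ almost everywhere, for each $\xi \in \Z^d \setminus \{0\}$. A.~Boos and B.~Saussol~\cite{BoosSaussol} turned this into a necessary and sufficient condition, in terms of Rajchman measures. They also studied bundles of compact Lie groups and, in~\cite{BoosSaussolChacon}, Chacon transformations.

We prove a necessary and sufficient condition when the fibre is a product of a torus and of arbitrary translation surfaces, the directions on the latter being absolutely continuously distributed. It contains both criteria for flows on tori bundles. Its main application is the following statement, which appears in~\cite{Thomine} as an open conjecture of Boshernitzan.

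\begin{theorem}[Corollary of Theorem~\ref{thm:Main}]
\label{thm:Intro}
For every compact translation surface $X$, the geodesic flow on $(T^1 X, \Liouv)$ exhibits Keplerian shear. So does the billiard flow in every rational polygon.
\end{theorem}

Two earlier works are closest to this result. J.~Chaika and P.~Hubert~\cite{ChaikaHubert} proved that large circles equidistribute along a set of radii of density one, for almost every surface in each $\SL_2(\R)$-orbit. F.~Arana-Herrera, J.~Chaika and G.~Forni~\cite{ACF} proved that a surface with no affine map onto a circle is weakly mixing in almost every direction. Both results leave out a set of times of density zero, whereas Theorem~\ref{thm:Intro} has no exceptional times and no exceptional surfaces. Along the way we recover the weak mixing theorem of~\cite{ACF}, and we extend the theorem of~\cite{ChaikaHubert} on circles to all surfaces.

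\medskip
\textbf{\textsc{Organization of the article}}
\smallskip

Section~\ref{sec:Bundles} states a theorem of mixing in measure, from which it derives the criterion and its applications. The next four sections prove that theorem.

Section~\ref{sec:Renormalization} gathers estimates on the action of $\SL_2(\R)$. Section~\ref{sec:Spectral} shows that spectral measures, at any given small scale, seldom look like atoms. Section~\ref{sec:Wavefronts} proves a Diophantine estimate, which forces the fragments of a wavefront to land at many different heights. Section~\ref{sec:Mixing} combines these two facts through an uncertainty principle.

Section~\ref{sec:Without} briefly discusses the hypotheses of the criterion.

\medskip
\textbf{\textsc{A note on the method}}
\smallskip

We rely on the isolation results of A.~Eskin, M.~Mirzakhani and A.~Mohammadi~\cite{EMM}, and on G.~Forni's study of the Hodge norm~\cite{Forni}, from which we also borrow the use of subharmonicity. Lemma~\ref{lem:Veech} is a finite-scale form of Veech's criterion~\cite{Veech}. Playing this criterion against the expansion of the Kontsevich--Zorich cocycle is the strategy of~\cite{AvilaForni, ChaikaForni, ACF}; the last of these also works in a rational subbundle, as we do. Exterior powers are used in Section~\ref{sec:Wavefronts} in the spirit of quantitative non-divergence~\cite{KleinbockMargulis}. Lemma~\ref{lem:Uncertainty} is a martingale variant of the fractal uncertainty principle which S.~Dyatlov and L.~Jin~\cite{DyatlovJin} obtained by Dolgopyat's method.

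\medskip
\textbf{\textsc{Open problems}}
\smallskip

Boshernitzan's question has a stronger, pointwise form~\cite[Question~1]{ChaikaHubert}: do the circles around \emph{every} point equidistribute along \emph{all} radii? We do not settle it. Corollary~\ref{cor:Circles} gives all radii in mean square over the centre, and every centre along a set of radii of density one. We also leave open the speed of convergence in Theorem~\ref{thm:Intro}.

\section{Bundles of translation surfaces}
\label{sec:Bundles}

\subsection{Setting and main theorem}

Translation surfaces are compact, connected and of area $1$. Let $X$ be such a surface, and $\Sigma$ its set of cone points. For $w \in \R^2$, let $\phi_w$ move each point along the straight segment of holonomy $w$. This map is defined almost everywhere, and $(\phi_{tw})_{t \in \R}$ is an area-preserving flow. We put $e_\theta := (\cos\theta, \sin\theta)$. Norms and inner products of functions are those of $\Lbb^2$.

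\begin{definition}
Let $\Xi(X)$ be the discrete group of the $\xi \in \R^2$ such that $\xi_1 \de x + \xi_2 \de y$ has integer periods on closed curves. Fix $p_0 \in X$ and, for $\xi \in \Xi(X)$, put
\[
\chi_\xi(p) := \exp \left( 2\pi i \int_{p_0}^p \xi_1 \de x + \xi_2 \de y \right).
\]
We write $\Lbb^2_\perp(X)$ for the orthogonal complement of these functions in $\Lbb^2(X)$.
\end{definition}

Since $\chi_\xi \circ \phi_w = e^{2\pi i \langle \xi, w \rangle} \chi_\xi$, the functions $\chi_\xi$ are orthonormal. In genus one they form the Fourier basis, and $\Lbb^2_\perp(X) = \{0\}$. For a typical surface of higher genus, $\Xi(X) = \{0\}$. The following result is proved in Section~\ref{sec:Mixing}.

\begin{theorem}[Mixing in measure]
\label{thm:Mixing}
Let $X$ be a translation surface. Let $\nu$ be a probability measure on $\R^2 \setminus \{0\}$ whose image under $w \mapsto w/|w|$ is absolutely continuous. Then, for all $f \in \Lbb^2_\perp(X)$ and $f' \in \Lbb^2(X)$,
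\[
\lim_{t \to +\infty} \int \left| \langle f \circ \phi_{tw}, f' \rangle \right| \dd \nu(w) = 0.
\]
\end{theorem}

Our main theorem involves:
\begin{itemize}
\item a probability space $(M,\mu)$;
\item a fibre $F = \Tbb^d \times X_1 \times \cdots \times X_k$, where $d, k \geq 0$ and the $X_j$ are translation surfaces;
\item a measurable map $v = (v_0, \ldots, v_k) : M \to \R^d \times (\R^2)^k$.
\end{itemize}
These data define a flow on $\Omega := M \times F$, which preserves $\mu \otimes \Leb$:
\[
g_t(m, p_0, \ldots, p_k) := \left( m,\ p_0 + tv_0(m),\ \phi_{tv_1(m)} p_1, \ldots,\ \phi_{tv_k(m)} p_k \right).
\]
Put $\Xi(F) := \Z^d \times \Xi(X_1) \times \cdots \times \Xi(X_k)$.

\begin{theorem}
\label{thm:Main}
Assume that, for $1 \leq j \leq k$, the vector $v_j$ is almost surely non-zero and the law of $v_j/|v_j|$ is absolutely continuous. Then $(\Omega, \mu \otimes \Leb, (g_t))$ exhibits Keplerian shear if and only if
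\begin{equation}
\label{eq:Rajchman}
\lim_{t \to +\infty} \int_{\{\langle \xi, v \rangle \neq 0\}} e^{2\pi i t \langle \xi, v \rangle} \dd \mu = 0 \quad \text{for all } \xi \in \Xi(F).
\end{equation}
\end{theorem}

\begin{proof}
By von Neumann's ergodic theorem, Keplerian shear holds as soon as $f \circ g_t$ has a weak limit for each $f$. This may be checked on total families of observables.

For $\xi \in \Xi(F)$, let $\chi_\xi$ be the corresponding product function on $F$. The orthogonal complement of $\bigoplus_\xi \Lbb^2(M) \chi_\xi$ is spanned by the products $a \otimes f_0 \otimes \cdots \otimes f_k$ with $a$ bounded and $f_j \in \Lbb^2_\perp(X_j)$ for some $j \geq 1$. The correlation of such a function with any product $a' \otimes f_0' \otimes \cdots \otimes f_k'$, with $a'$ bounded, is at most a constant times $\int |\langle f_j \circ \phi_{tv_j}, f_j' \rangle| \dd \mu$. It tends to $0$ by Theorem~\ref{thm:Mixing}.

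On $\Lbb^2(M)\chi_\xi$, the flow acts by multiplication by $e^{2\pi i t \langle \xi, v \rangle}$, and we argue as in~\cite{BoosSaussol}. If~\eqref{eq:Rajchman} holds, it still holds when $\mu$ is multiplied by a trigonometric polynomial in $\langle \xi, v \rangle$. By density and conditioning, it holds when $\mu$ is multiplied by any integrable function, which gives weak convergence. Conversely, under Keplerian shear the integral in~\eqref{eq:Rajchman} converges. Its Ces\`aro averages tend to $0$, so its limit is $0$.
\end{proof}

\subsection{Examples}

For $k=0$, Theorem~\ref{thm:Main} is the criterion of~\cite{BoosSaussol}, and the next corollary is the main theorem of~\cite{Thomine} (a tori bundle is trivial off a null set).

\begin{corollary}
\label{cor:Smooth}
Let $M$ be a $\Ccal^1$ manifold, $\mu \ll \Leb$, and $v$ of class $\Ccal^1$. Assume that each of the $1$-forms $\det(v_j, \de v_j)$, for $1 \leq j \leq k$, and $\de \langle \xi, v \rangle$, for $\xi \in \Xi(F) \setminus \{0\}$, is non-zero almost everywhere. Then the system exhibits Keplerian shear.
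\end{corollary}

\begin{proof}
The maps $v_j/|v_j|$ and $\langle \xi, v \rangle$ are submersions on open sets of full measure, so their laws are absolutely continuous. The Riemann--Lebesgue lemma gives~\eqref{eq:Rajchman}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Intro}]
Apply Corollary~\ref{cor:Smooth} with $F = X$, $M = \R/2\pi\Z$ and $v(\theta) = e_\theta$. The billiard flow in a rational polygon is a factor of the geodesic flow on its unfolding, and Keplerian shear passes to factors.
\end{proof}

\subsection{An application: illumination by circles}

For a function $f$ on $X$, put $\Ccal_t f(p) := \frac{1}{2\pi} \int_0^{2\pi} f(\phi_{te_\theta} p) \dd \theta$.

\begin{corollary}
\label{cor:Circles}
Let $X$ be any translation surface.
\begin{enumerate}[(i)]
\item For all $f \in \Lbb^2(X)$, we have $\|\Ccal_t f - \int f\| \to 0$ as $t \to +\infty$.
\item For almost all $(\theta, \theta')$, the flows in the directions $\theta$ and $\theta'$ are disjoint.
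\item For every $p \in X \setminus \Sigma$, there is a set of radii of density one along which $\Ccal_t f(p) \to \int f$ for all continuous $f$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) We may take $f$ Lipschitz. Almost every direction is uniquely ergodic~\cite{KMS}, so Theorem~\ref{thm:Intro} gives weak convergence. Compactness comes from velocity averaging~\cite{GLPS}. Let $G(p,\theta)$ be the product of $f(\phi_{te_\theta}p)$ with a smooth cut-off supported in a flat chart. Both $G$ and $\partial_{e_\theta} G$ are bounded uniformly in $t$. After a Fourier transform in $p$, the Cauchy--Schwarz inequality gives
\[
\left| \int \widehat{G}(\zeta,\theta) \dd \theta \right|^2 \leq \frac{2\pi}{\sqrt{1+|\zeta|^2}} \int \left( 1+\langle \zeta, e_\theta \rangle^2 \right) |\widehat{G}(\zeta,\theta)|^2 \dd \theta.
\]
So $(\Ccal_t f)$ is bounded in $H^{1/2}_{\rm loc}(X \setminus \Sigma)$ and in $\Lbb^\infty$, hence relatively compact in $\Lbb^2$.

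\smallskip
(ii) Fix a minimal and uniquely ergodic direction $\theta$, with Koopman operators $U_t$. We recall Katok's argument~\cite{Katok}. The first return map to a transversal segment $I$ cuts $X$ into at most $N$ rectangular towers, with $N$ independent of $I$. Take the largest tower, and then the longest interval exchanged by the first return map to its base; let $t$ be the return time of this interval. The part of the tower above it has area at least $N^{-2}$, and $\phi_{te_\theta}$ moves its points by at most $|I|$. Shrinking $I$ and using ergodicity, we get $c>0$ and $t_n \to +\infty$ such that $U_{t_n} \to c \id + (1-c) \Psi$ weakly, where $\Psi$ is a Markov operator commuting with the flow.

Let $U_t'$ be the Koopman operators in the direction $\theta'$. By Theorem~\ref{thm:Mixing}, after extraction, $U'_{t_n} \to 0$ weakly on $\Lbb^2_\perp(X)$ for almost every $\theta'$. In particular $U'$ has no eigenfunction in $\Lbb^2_\perp(X)$; when $\Xi(X) = \{0\}$, this is the theorem of~\cite{ACF}. Moreover, for almost every $\theta'$, none of the eigenvalues of $U'$ on the $\chi_\xi$, $\xi \neq 0$, is an eigenvalue of $U$. The product flow is then ergodic.

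Let $\Phi$ be the Markov operator of a joining, so that $\Phi U_t' = U_t \Phi$. It vanishes on $\chi_\xi$ for $\xi \neq 0$. Passing to the limit along $(t_n)$, we see that $c\Phi + (1-c)\Psi\Phi$ is the operator $f \mapsto \int f$ of the product joining. This joining is ergodic, hence extremal, so it is equal to $\Phi$.

\smallskip
(iii) By (ii) and~\cite{KMS}, the product of the flows in almost every pair of directions is uniquely ergodic. Chaika and Hubert show that this property implies (iii); see~\cite[Proposition~1 and the proof of Theorem~1]{ChaikaHubert}.
\end{proof}

\section{General properties of the renormalization}
\label{sec:Renormalization}

Until the end of Section~\ref{sec:Mixing}, we fix a surface $X$ of genus $\gen \geq 2$. The letter $C$ stands for positive constants which depend only on $X$.

\subsection{The Hodge norm}

Let $\Hcal$ be the stratum of area one surfaces containing $X$, and $\Ocal := \SL_2(\R) X$. We see $Y \in \Ocal$ as the same space as $X$, with the same area form and new flat coordinates $(x,y)$. When we work on $Y$, the symbols $\de x$, $\de y$, $\partial_x$, $\partial_y$ and $\phi_w$ refer to these coordinates. Put
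\[
a_u := \begin{pmatrix} e^u & 0 \\ 0 & e^{-u} \end{pmatrix}, \qquad
h_s := \begin{pmatrix} 1 & -s \\ 0 & 1 \end{pmatrix}, \qquad
X_{u,s} := a_u h_s X.
\]
The direction $(s,1)$ of $X$ is vertical on $X_{u,s}$, and
\begin{equation}
\label{eq:Window}
X_{u,\, s+e^{-2k}\varsigma} = a_{u-k} h_\varsigma X_{k,s}.
\end{equation}

Let $H := H^1(X,\R)$, with its intersection form $c \cdot c'$. We write $\|\cdot\|_Y$ for the $\Lbb^2$ norm of $1$-forms on $Y$, for the Hodge norm on $H$ (the least norm of a representative), and for the induced norms on the exterior powers of $H$. Each $c \in H$ has an orthogonal decomposition
\[
c = c^x \de x + c^y \de y + c^\perp,
\]
where $\de x$ and $\de y$ are orthonormal and $c^\perp$ lies in their symplectic complement $H^\perp$. Neither $c^\perp$ nor the $1$-form $c^\parallel := c^x \de x + c^y \de y$ depends on $Y \in \Ocal$. From $Y$ to $a_u h_s Y$, the coordinates $(c^x,c^y)$ become $(e^{-u}c^x, e^u(c^y+sc^x))$.

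These norms are functions on the Teichm\"uller disc $\Dbb = \SO_2 \backslash \SL_2(\R)$. We give it the metric of curvature $-4$, for which $d(Y,a_uY) = |u|$. The norm of a form or of a class changes by a factor at most $e^{d(Y,Y')}$ from $Y$ to $Y'$. The space $H^{1,0} \subset H \otimes \C$ of classes of holomorphic forms varies holomorphically over $\Dbb$. By~\cite[Section~2]{Forni}, there is a continuous function $\Lambda : \Hcal \to [0,1)$ such that
\begin{equation}
\label{eq:Forni}
\left| \frac{\de}{\de u} \log \|c\|_{a_uY} \right| \leq \Lambda(a_uY) \quad \text{for all } c \in H^\perp \setminus \{0\}.
\end{equation}

Let $\Acal_u \Phi(Y)$ be the mean of a function $\Phi$ on the circle of $\Dbb$ with centre $Y$ and radius $u$. If $\Phi>0$ changes by a factor at most $C$ over distances at most $1$, then
\begin{equation}
\label{eq:Shadow}
\int_{-1}^1 \Phi(a_u h_s Y) \dd s \leq C \Acal_u \Phi(Y) \quad \text{for all } u \geq 0.
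\end{equation}
Indeed, the rotation of angle $\theta \in [-\pi/4,\pi/4]$ equals $l_\theta h_{\tan\theta}$ with $l_\theta$ lower triangular, and $a_u l_\theta a_{-u}$ stays bounded.

\subsection{Cylinders and recurrence}

For $Y \in \Hcal$, let $W^0(Y)$ be the space of real cohomology classes which vanish on the core curves of all flat cylinders. Let $W(Y)$ be its symplectic orthogonal. It is a rational subspace, constant along $\SL_2(\R)$-orbits. Put $W := W(X)$.

\begin{lemma}
\label{lem:Tautological}
The classes of $\de x$ and $\de y$ belong to $W$.
\end{lemma}

\begin{proof}
Represent a class of $W^0(X)$ by a smooth form $\beta$ which vanishes near $\Sigma$. Let $\theta$ be a uniquely ergodic direction without saddle connections. By~\cite{Masur}, it is a limit of directions of cylinders. By unique ergodicity, the normalized length measures on their core curves converge to the area. Hence $\int_X \beta(e_\theta) = 0$. Using two independent directions, we get $\int \beta \wedge \de x = \int \beta \wedge \de y = 0$.
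\end{proof}

Cylinders persist under small deformations, so $W(Y') \supset W(Y)$ for $Y'$ close to $Y$. Hence $\Ncal := \{Y \in \Hcal : \dim W(Y) < \dim W\}$ is closed and invariant. By~\cite[Theorem~2.2]{EMM}, it is a finite, possibly empty, union of affine invariant submanifolds. Add up the functions that~\cite[Proposition~2.13]{EMM} attaches to these submanifolds and to the empty set. We get an $\SO_2$-invariant function $V : \Hcal \setminus \Ncal \to [1,+\infty)$ and constants $b, \tau \geq 1$ such that:
\begin{itemize}
\item the sublevel sets of $V$ are relatively compact in $\Hcal \setminus \Ncal$;
\item $V$ changes by a factor at most $C$ over distances at most $1$ in $\Dbb$;
\item $\Acal_u V \leq V/4 + b$ for all $u \geq \tau$.
\end{itemize}
With~\eqref{eq:Shadow}, this yields
\begin{equation}
\label{eq:Recurrence}
\int_{-1}^1 V(X_{u,s}) \dd s \leq C \quad \text{for all } u \geq 0.
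\end{equation}
Let $\Kcal_Q$ be the closure in $\Hcal$ of $\{Y \in \Ocal : V(Y) \leq Q\}$. On this compact set $\dim W(Y) = \dim W$, so $W(Y)$ is locally constant.

We write $C_Y$ for any quantity of the form $C V(Y)^C$.

\begin{lemma}
\label{lem:Geometry}
For all $Y \in \Ocal$:
\begin{enumerate}[(a)]
\item $\|G - \int G\| \leq C_Y \|\de G\|_Y$ for each Lipschitz function $G$;
\item each $c \in H$ has a smooth representative, vanishing near $\Sigma$, whose coefficients and their first derivatives are bounded by $C_Y \|c\|_Y$;
\item the Poincar\'e dual of a closed curve of length $\ell$ has norm at most $C_Y \ell$;
\item non-zero integer elements of the exterior powers of $H$ have norm at least $1/C_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Kcal_{4b}$, these bounds hold with a uniform constant by compactness. For (b), subtract from the harmonic representative the differential of a truncated primitive near each cone point; (c) follows from (b) by duality.

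If $V(Y) > 4b$, then $\Acal_\tau V(Y) \leq V(Y)/2$, so $V$ is halved at some point at distance $\tau$. Iterating, any $Y \in \Ocal$ is the image of a surface of $\Kcal_{4b}$ under a matrix of norm at most $C_Y$. We transport the four bounds by this matrix.
\end{proof}

\subsection{Growth of cohomology classes}

We first show that exponential contraction is rare, in all exterior powers.

\begin{lemma}
\label{lem:NoContraction}
For all $Y \in \Ocal$, $u \geq 0$ and $w \in \bigwedge^k H \setminus \{0\}$,
\[
\Leb \left\{ s \in [-1,1] : \|w\|_{a_u h_s Y} \leq e^{-u/3} \|w\|_Y \right\} \leq C e^{-u/C}.
\]
\end{lemma}

\begin{proof}
Along a geodesic of the Siegel space, $\|w\|^2$ is a sum of exponentials with non-negative coefficients. So $\log\|w\|$ is convex on this K\"ahler manifold, hence plurisubharmonic. The period map being holomorphic, $\log\|w\|$ is subharmonic on $\Dbb$. It is also $2\gen$-Lipschitz.

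Therefore $\varphi := \|w\|^{-\gamma}$ satisfies $\Delta \varphi \leq 4\gen^2\gamma^2 \varphi$ for any $\gamma>0$. Its circle means $m(u) := \Acal_u\varphi(Y)$ satisfy $(\sinh(2u) m')' \leq 4\gen^2\gamma^2 \sinh(2u) m$. Integrating, $m'(u) \leq 2\gen^2\gamma^2 \max_{[0,u]} m$, whence $m(u) \leq e^{2\gen^2\gamma^2u} m(0)$. Take $\gamma = 1/(12\gen^2)$, and use~\eqref{eq:Shadow} and Markov's inequality.
\end{proof}

For classes in $W$, there is actual expansion.

\begin{lemma}
\label{lem:Expansion}
There is $\gamma \in (0,1)$ such that, for all $Y \in \Ocal$, $u \geq 0$ and $c \in W \setminus \{0\}$,
\[
\int_{-1}^1 \|c\|_{a_u h_s Y}^{-\gamma} \dd s \leq C V(Y) e^{-u/C} \|c\|_Y^{-\gamma}.
\]
\end{lemma}

\begin{proof}
Choose $\gamma \in (0,1)$ with $e^{\gamma\tau} \leq 2$, and put $\varphi := \|c\|^{-\gamma}$. We claim that, for any $Y \in \Hcal$ and $c \in W(Y) \setminus \{0\}$,
\begin{equation}
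\label{eq:Strict}
\Acal_u \varphi(Y) < \varphi(Y) \quad \text{for all } u>0.
\end{equation}

Normalize $\|c\|_Y = 1$. Let $z$ be the real class such that $z+ic$ is holomorphic on $Y$; then $z \cdot c = 1$. Fix a real Lagrangian subspace $L$ containing $c$. For $Y'$ in the disc of $Y$, the space $H^{1,0}$ is complementary to $L \otimes \C$, so it meets $z + L \otimes \C$ at a single point $\zeta(Y')$. The map $\zeta$ is holomorphic, and $\zeta(Y) = z+ic$. The function
\[
q := \|\re\zeta\|_{Y'}^2 = \|\im\zeta\|_{Y'}^2 = \re\zeta \cdot \im\zeta = z \cdot \im\zeta
\]
is therefore harmonic, with $q(Y) = 1$. The Hodge inner product of $\im\zeta$ and $c$ is $\re\zeta \cdot c = 1$. Hence $\|c\|_{Y'}^{-2} \leq q$, with equality only if $\im\zeta = qc$. By concavity,
\[
\Acal_u\varphi(Y) \leq \Acal_u(q^{\gamma/2})(Y) \leq 1.
\]
In case of equality, $q=1$ and $\im\zeta = c$ on a circle. Then $\zeta$ is constant, so $\|z\|_{Y'} = 1$ on the whole disc. Now $\|z\|_{Y'}^2$ is at least the modulus of any cylinder times the square of the period of $z$ on its core, and this modulus is unbounded on the disc. So $z \in W^0(Y)$, which contradicts $z \cdot c = 1$. This proves~\eqref{eq:Strict}.

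\smallskip
By compactness, there is $\eta>0$, independent of $c$, such that $\Acal_\tau\varphi \leq (1-2b\eta)\varphi$ on $\Kcal_{8b}$. We also have $\Acal_\tau(V\varphi) \leq (V/2+2b)\varphi$ everywhere. Put $\Phi := (1+\eta V)\varphi$. Treating separately the cases $V \leq 8b$ and $V>8b$, we get on $\Ocal$
\[
\Acal_\tau\Phi \leq \left( 1+\tfrac{3}{4}\eta V \right) \varphi \leq \frac{1+3\eta/4}{1+\eta}\, \Phi.
\]
By~\eqref{eq:Strict}, $\varphi$ is superharmonic, so $u \mapsto \Acal_u\varphi(Y)$ is non-increasing. The operator $\Acal_\tau^k$ is an average of operators $\Acal_{u'}$ with $u' \leq k\tau$. Thus $\Acal_u\varphi \leq \Acal_\tau^k\varphi \leq \Acal_\tau^k\Phi$ for $k = \lfloor u/\tau \rfloor$. We conclude with~\eqref{eq:Shadow}.
\end{proof}

\section{Spreading of spectral measures}
\label{sec:Spectral}

In this section, $f \in \Lbb^2_\perp(X)$ is $1$-Lipschitz on $X$, and $|f| \leq 1$. Let $\partial_1 f$ be its horizontal derivative on $X$. On $X_{u,s}$, we have $\partial_x f = e^{-u} \partial_1 f$. For $Y \in \Ocal$, let $D = -i\partial_y$ be the self-adjoint generator of the vertical flow, and $\sigma_Y$ the spectral measure of $f$ for $D$. Lipschitz functions belong to the domain of $D$.

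\begin{definition}
Let $\sigma$ be a finite measure on $\R$, $\kappa \in (0,1)$ and $\rho>0$. A point $\lambda$ is \emph{$(\kappa,\rho)$-concentrated} if
\[
\sigma \{ \lambda' : \kappa\rho \leq |\lambda'-\lambda| \leq \rho \} < \kappa\, \sigma([\lambda-\rho, \lambda+\rho]).
\]
We write $\Conc(\sigma;\kappa,\rho)$ for the $\sigma$-measure of the set of these points.
\end{definition}

\begin{proposition}
\label{prop:Spectral}
For each $\eps>0$, there is $\kappa \in (0,1)$ such that, for all $\rho>0$,
\[
\limsup_{u \to +\infty} \int_{-1}^1 \Conc(\sigma_{X_{u,s}};\kappa,\rho) \dd s \leq \eps.
\]
\end{proposition}

We first show that concentration makes $f$ correlate with nearly affine maps to the circle. We then bound these correlations by following them back along the renormalization.

\subsection{Nearly affine maps to the circle}

Let $\Gamma := H^1(X,2\pi\Z)$. If $\chi : X \to \Sbb_1 \subset \C$ is Lipschitz, the closed form $\de\chi/(i\chi)$ has a class $n \in \Gamma$, which we call the class of $\chi$. The \emph{defect} of $\chi$ is the form $\beta_\chi := \de\chi/(i\chi) - n^\parallel$. It represents $n^\perp$, and it is orthogonal to $\de x$ and $\de y$. For $Y \in \Ocal$ and $\eps \in (0,1)$, put
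\[
\Mcal_\eps(Y) := \sum_{\substack{n \in \Gamma \cap W \\ |n^x| \leq 1}} \sup \left\{ |\langle f,\chi \rangle|^2 : \chi \text{ has class } n,\ \|\beta_\chi\|_Y \leq \eps \right\},
\]
with $\sup\emptyset = 0$. For $G \in \Lbb^2(Y)$ and $\lambda \in \R$, put
\[
\Dcal_\lambda(G)^2 := \int_{-1}^1 \|G \circ \phi_{(r,0)} - G\|^2 + \|G \circ \phi_{(0,r)} - e^{i\lambda r} G\|^2 \dd r.
\]

\begin{lemma}
\label{lem:Flat}
Given $Q \geq 1$ and $\eps>0$, there is $\eps_0>0$ with the following property. Let $Y \in \Ocal$ with $V(Y) \leq Q$, and let $\lambda \in \R$. If $\|G\|=1$ and $\Dcal_\lambda(G) \leq \eps_0$, there is a Lipschitz map $\chi : X \to \Sbb_1$, with class in $W$, such that
\[
\|G-\chi\| \leq 1/2, \qquad \|\de\chi/(i\chi) - \lambda \de y\|_Y \leq \eps.
\]
\end{lemma}

\begin{proof}
All bounds in this proof depend only on $Q$ and $X$. Cover $Y$ by boundedly many simply connected patches $P_j$ of definite size, each being a square with horizontal and vertical sides, or a union of such squares around a cone point. Choose a uniformly Lipschitz partition of unity $(\varrho_j)$, with $\varrho_j$ supported in $P_j$ at a definite distance from $\partial P_j$. Let $y_j$ be a primitive of $\de y$ on $P_j$.

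Two points of a rectangle are joined by a horizontal and a vertical segment. So the variance of $Ge^{-i\lambda y_j}$ on a rectangle of definite size in $P_j$ is $O(\eps_0^2)$. A patch around a cone point is a bounded chain of rectangles, in which consecutive ones share a square. Hence, for every $j$, there is a constant multiple $G_j$ of $e^{i\lambda y_j}$ such that $\|G-G_j\|_{\Lbb^2(P_j)} = O(\eps_0)$.

The function $|G_j-G_k|$ is locally constant on $P_j \cap P_k$, so it is $O(\eps_0)$ where the supports of $\varrho_j$ and $\varrho_k$ meet. Put $\widetilde{G} := \sum_j \varrho_j G_j$. Then $\|\widetilde{G}-G\| = O(\eps_0)$ and, since $\sum_j \de\varrho_j = 0$,
\[
\de\widetilde{G} - i\lambda \widetilde{G} \de y = \sum_j G_j \de\varrho_j = O(\eps_0) \quad \text{in } \Lbb^\infty.
\]
Thus $|\widetilde{G}|$ is $O(\eps_0)$-Lipschitz, and $|\widetilde{G}| = 1+O(\eps_0)$. For small $\eps_0$, the map $\chi := \widetilde{G}/|\widetilde{G}|$ satisfies both estimates. Its class is within $O(\eps_0)$ of $\lambda \de y$, which lies in $W$ by Lemma~\ref{lem:Tautological}. Since $W$ is rational and locally constant on $\Kcal_Q$, the distance from $W$ to $\Gamma \setminus W$ is bounded below there. So the class of $\chi$ lies in $W$.
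\end{proof}

\begin{lemma}
\label{lem:Veech}
Given $Q \geq 1$ and $\eps \in (0,1)$, there is $C'$ such that, if $Y = X_{u,s}$ satisfies $V(Y) \leq Q$ and if $J \geq 2$,
\[
\Conc(\sigma_Y;J^{-2},J) \leq C' (J^{-1/2} + e^{-2u}) + 16 \Mcal_\eps(Y).
\]
\end{lemma}

\begin{proof}
Let $(\lambda_j)$ be a maximal family of $(J^{-2},J)$-concentrated points at mutual distances greater than $J$. Put $m_j := \sigma_Y([\lambda_j-J,\lambda_j+J])$. It is enough to bound $\sum_j m_j$. Note that
\begin{equation}
\label{eq:Separated}
\sum_j m_j \leq 2, \qquad \sum_{j :\, |\lambda-\lambda_j|>J} |\lambda-\lambda_j|^{-2} \leq CJ^{-2} \quad \text{for all } \lambda \in \R.
\end{equation}
Let $f_j$ be the spectral projection of $f$ on $\{|\lambda-\lambda_j|<1/J\}$. The set $\{1/J \leq |\lambda-\lambda_j| \leq J\}$ has mass less than $J^{-2}m_j$, so $m_j \leq 2\|f_j\|^2$.

Put $\ell := J^{-1/2}$ and $F_j := \ell^{-1} \int_0^\ell e^{-i\lambda_j r'} f \circ \phi_{(0,r')} \dd r'$. The spectral multiplier which sends $f$ to $F_j$ is bounded by $\min(1, 2\sqrt{J}/|\lambda-\lambda_j|)$, and is within $|\lambda-\lambda_j|$ of $1$. By~\eqref{eq:Separated},
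\[
\sum_j \|F_j-f_j\|^2 \leq C/J.
\]

The maps $\phi_{(r,0)}$ and $\phi_{(0,r')}$ commute outside a set of area $C|rr'|$. Indeed, an exceptional point is the end of a segment issued from $\Sigma$, with holonomy in $[-|r|,|r|] \times [-|r'|,|r'|]$. We apply Bessel's inequality for $\ell^{-1}$-separated frequencies at each point of $Y$, and use $|\partial_x f| \leq e^{-u}$. For $|r| \leq 1$, this gives
\[
\sum_j \|F_j \circ \phi_{(r,0)} - F_j\|^2
\leq \frac{C}{\ell} \int_0^\ell \|f \circ \phi_{(0,r')} \circ \phi_{(r,0)} - f \circ \phi_{(0,r')}\|^2 \dd r'
\leq C(\ell + e^{-2u}).
\]
In addition, $\|f_j \circ \phi_{(0,r)} - e^{i\lambda_j r} f_j\| \leq \|f_j\|/J$. Altogether,
\[
\sum_j \Dcal_{\lambda_j}(f_j)^2 \leq C(J^{-1/2}+e^{-2u}).
\]

Let $\eps_0$ be given by Lemma~\ref{lem:Flat}. The indices with $\Dcal_{\lambda_j}(f_j) > \eps_0\|f_j\|$ contribute at most $C\eps_0^{-2}(J^{-1/2}+e^{-2u})$ to $\sum_j m_j$. For each other index, Lemma~\ref{lem:Flat} applied to $f_j/\|f_j\|$ provides a map $\chi_j$, of class $n_j \in W$. The quantities $\|\beta_{\chi_j}\|_Y$, $|n_j^x|$ and $|n_j^y-\lambda_j|$ are at most $\eps$; in particular the $n_j$ are distinct. Moreover,
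\[
m_j \leq 8|\langle f_j,\chi_j \rangle|^2 \leq 16|\langle f,\chi_j \rangle|^2 + 16|\langle f-f_j,\chi_j \rangle|^2.
\]
The first terms add up to at most $16\Mcal_\eps(Y)$. Since $\|(D-\lambda_j)\chi_j\| \leq 1$,
\[
|\langle f-f_j,\chi_j \rangle|^2 \leq 2J^{-2}m_j + 2\int_{|\lambda-\lambda_j|>J} \frac{\de\sigma_Y(\lambda)}{|\lambda-\lambda_j|^2}.
\]
By~\eqref{eq:Separated}, the second terms add up to at most $CJ^{-2}$.
\end{proof}

\subsection{The mass of nearly affine maps}

\begin{lemma}
\label{lem:Mass}
We have $\displaystyle \lim_{\eps \to 0} \limsup_{u \to +\infty} \int_{-1}^1 \min(1,\Mcal_\eps(X_{u,s})) \dd s = 0$.
\end{lemma}

\begin{proof}
Since $\Mcal_\eps(X_{u,s}) \leq \Mcal_{3\eps}(X_{\lceil u \rceil,s})$, we may assume that $u$ is an integer.

\medskip
\textsc{Step 1: Local amplitudes.}
\smallskip

For $n \in \Gamma$ and $Y \in \Ocal$, let
\[
\alpha_n(Y) := \sup \left\{ |\langle f,G \rangle| + |\langle \partial_1 f,G \rangle| : G \text{ Lipschitz},\ \|G\|^2 + \|\de G - iGn^\parallel\|_Y^2 \leq 1 \right\}.
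\]
This quantity changes by a factor at most $e^{d(Y,Y')}$ from $Y$ to $Y'$. The functions $G$ above satisfy $\|G\|^2 + \|(D-n^y)G\|^2 \leq 1$. If $\sigma'$ is the sum of the spectral measures of $f$ and $\partial_1 f$ on $Y$, we get $\alpha_n(Y)^2 \leq 2\int (1+(\lambda-n^y)^2)^{-1} \dd\sigma'(\lambda)$. By Lemma~\ref{lem:Geometry}(d), a unit ball of $H$ contains at most $C_Y$ points of $\Gamma$. Hence
\begin{equation}
\label{eq:Bessel}
\sum_{n \in \Gamma :\ |n^x| \leq 6,\ \|n^\perp\|_Y \leq 6} \alpha_n(Y)^2 \leq C_Y.
\end{equation}

If $\chi$ and $\chi'$ have the same class $n$, then
\begin{equation}
\label{eq:Comparison}
|\langle f,\chi \rangle| \leq |\langle f,\chi' \rangle| + C_Y \left( \|\beta_\chi\|_Y + \|\beta_{\chi'}\|_Y \right) \alpha_n(Y).
\end{equation}
To see this, multiply $\chi'$ by a constant so that $\chi = e^{i\varphi}\chi'$, with $\varphi$ real and of mean zero. Then $\de\varphi = \beta_\chi - \beta_{\chi'}$. The function $G := \chi-\chi'$ satisfies $\|G\| \leq \|\varphi\| \leq C_Y\|\de\varphi\|_Y$, and $\de G - iGn^\parallel = i(\chi\beta_\chi - \chi'\beta_{\chi'})$.

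\medskip
\textsc{Step 2: Following one class backwards.}
\smallskip

Fix $s$, and write $Y_k := X_{k,s}$. Let $n$ and $\chi$ appear in the definition of $\Mcal_\eps(Y_u)$, and put $\psi_k := \|n^\perp\|_{Y_k}$, so that $\psi_u \leq \eps$.

If $n^\perp = 0$, then $n$ is the class of some $\chi_\xi$, which is orthogonal to $f$. By~\eqref{eq:Comparison}, $|\langle f,\chi \rangle| \leq C_{Y_u} \eps\, \alpha_n(Y_u)$.

Assume that $n^\perp \neq 0$. Let $k_0$ be the largest integer $k \in [0,u]$ such that $\psi_k>1$ or $|n^x|>1$ on $Y_k$, with $k_0 := 0$ if there is none. For $k_0 \leq k \leq u$, both $\psi_k$ and $|n^x|$ are at most $3$ on $Y_k$. Let $\chi^{(k)}$ be a map of class $n$ whose defect is the representative of $n^\perp$ given by Lemma~\ref{lem:Geometry}(b) on $Y_k$. We claim that
\begin{equation}
\label{eq:Entry}
|\langle f,\chi^{(k)} \rangle| \leq C_{Y_k} (\psi_k+e^{-k})\, \alpha_n(Y_k) \quad \text{for } k=k_0.
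\end{equation}
If $k_0=0$ or $\psi_{k_0}>1$, this follows from the definition of $\alpha_n$. Otherwise $|n^x|>1$ on $Y_k$. Let $\beta^x$ be the coefficient of $\de x$ in the defect, so that $\partial_x\chi^{(k)} = i(n^x+\beta^x)\chi^{(k)}$. An integration by parts gives
\[
|\langle f,\chi^{(k)} \rangle| \leq e^{-k} |\langle \partial_1 f,\chi^{(k)} \rangle| + |\langle f,\beta^x\chi^{(k)} \rangle|.
\]
The defect and its first derivatives are bounded by $C_{Y_k}\psi_k$, so~\eqref{eq:Entry} holds in this case too.

We now use~\eqref{eq:Comparison} to pass from $\chi$ to $\chi^{(u)}$, and then from $\chi^{(k+1)}$ to $\chi^{(k)}$ down to $k_0$:
\[
|\langle f,\chi \rangle| \leq C_{Y_u} \eps\, \alpha_n(Y_u) + \sum_{k=k_0}^u C_{Y_k} (\psi_k+e^{-k})\, \alpha_n(Y_k).
\]
By~\eqref{eq:Bessel} and the triangle inequality in $\ell^2(\Gamma)$,
\begin{equation}
\label{eq:Telescope}
\Mcal_\eps(Y_u)^{1/2} \leq C_{Y_u}\eps + \sum_{k=0}^u C_{Y_k} \left( S_k(s) + S_k'(s) \right).
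\end{equation}
Here $S_k(s)^2 := \sum_n \psi_k^2 \alpha_n(Y_k)^2$ and $S_k'(s)^2 := e^{-2k} \sum_n \alpha_n(Y_k)^2$. Both sums run over the $n \in \Gamma \cap W$ such that $|n^x| \leq 3$ on $Y_k$, $\psi_k \leq 3$ and $0<\psi_u \leq \eps$.

\medskip
\textsc{Step 3: Averaging over the direction.}
\smallskip

Fix $k$. Cover $[-1,1]$, with multiplicity at most $2$, by subintervals $I$ of length $2e^{-2k}$. Let $s_0$ be the centre of $I$, and $Y := X_{k,s_0}$. For $s \in I$, the coordinate $n^x$ is the same on $Y_k$ and on $Y$. The quantities $\|n^\perp\|$ and $\alpha_n$ differ by a factor at most $2$, and $V$ by a factor at most $C$.

If $n \in W$, then $n^\perp \in W$ by Lemma~\ref{lem:Tautological}. By~\eqref{eq:Window} and Lemma~\ref{lem:Expansion}, when $n^\perp \neq 0$, the proportion of $s \in I$ for which $\psi_u \leq \eps$ is at most
\[
C_Y e^{-(u-k)/C} \left( \eps/\|n^\perp\|_Y \right)^\gamma.
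\]
As $\gamma \leq 2$, we deduce from~\eqref{eq:Bessel} that the mean of $S_k^2$ on $I$ is at most $C_Y \eps^\gamma e^{-(u-k)/C}$. The mean of $(S_k')^2$ is at most $C_Ye^{-2k}$. For fixed $k$, it also tends to $0$ as $u \to +\infty$, by dominated convergence in the sum~\eqref{eq:Bessel}.

Choose $\vartheta \in (0,1)$ so small that the accumulated factors $C_Y$, raised to the power $\vartheta$, are at most $CV(Y)$. Raise~\eqref{eq:Telescope} to the power $\vartheta$, and use subadditivity, Jensen's inequality on each $I$, and~\eqref{eq:Recurrence}:
\[
\int_{-1}^1 \Mcal_\eps(X_{u,s})^{\vartheta/2} \dd s \leq C\eps^\vartheta + C\sum_{k=0}^u \left( \eps^\gamma e^{-(u-k)/C} \right)^{\vartheta/2} + \sum_{k=0}^u o_k(u).
\]
Here $o_k(u) \leq Ce^{-\vartheta k}$, and $o_k(u) \to 0$ as $u \to +\infty$ for each $k$. The upper limit of the right-hand side is at most $C\eps^{\gamma\vartheta/2}$, which proves the lemma.
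\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Spectral}]
The measure $\sigma_{a_uY}$ is the dilate of $\sigma_Y$ by $e^u$. So the upper limit does not depend on $\rho$, and we take $(\kappa,\rho) = (J^{-2},J)$. Recall that $\Conc \leq 1$. By~\eqref{eq:Recurrence} and Lemma~\ref{lem:Veech}, for any $Q$ and $\eps_1$, the upper limit is at most
\[
\frac{C}{Q} + 16 \limsup_{u \to +\infty} \int_{-1}^1 \min(1,\Mcal_{\eps_1}(X_{u,s})) \dd s + \frac{2C'(Q,\eps_1)}{\sqrt{J}}.
\]
Choose $Q$ large, then $\eps_1$ small by Lemma~\ref{lem:Mass}, and then $J$ large.
\end{proof}

\section{Spreading of wavefronts}
\label{sec:Wavefronts}

Suppose that two long trajectories start from the same point, have the same vertical displacement, and end in a common rectangle at almost the same height. Together they form a closed curve whose vertical period is tiny. The next proposition rules out such curves, at one scale at least among $2\gen+1$.

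\begin{proposition}
\label{prop:Diophantine}
For each $\eps>0$, there are $\delta \in (0,1)$ and $A>1$ with the following property. Let $R$ be large enough, put $R_j := R^{A^j}$ and $K := R_{2\gen}$, and let $T \geq K$. Then, for all $s \in [-1,1]$ outside a set of measure $\eps$, there is $j \in \{0,\ldots,2\gen\}$ such that no class $c \in H^1(X,\Z)$ satisfies
\begin{equation}
\label{eq:Resonance}
\|c\| \leq R_j^{1+\delta}, \qquad |c^y| \geq R_j^{1-\delta}, \qquad |c^x| \leq 2/K \qquad \text{on } X_{\log(T/R_j),\,s}.
\end{equation}
\end{proposition}

\begin{proof}
Put $U := \log T$ and $u_j := 12\gen\log R_j$. By~\eqref{eq:Recurrence} and Markov's inequality, there is $Q$, depending only on $\eps$ and $X$, such that the following holds for $s$ outside a set of measure $\eps/2$:
\begin{itemize}
\item for each $j<2\gen$, we have $V(X_{U-u_j,s}) \leq Q$;
\item for each $j \leq 2\gen$, we have $V(X_{u,s}) \leq Q$ for at least half of the $u \in [U-\log R_j,U]$.
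\end{itemize}
Choose $\delta>0$ with $\Lambda \leq 1-6\delta$ on $\Kcal_Q$, and put $A := 24\gen/\delta$. Then
\begin{equation}
\label{eq:Parameters}
e^{2u_j} = R_{j+1}^\delta \leq K \quad \text{for } j<2\gen,
\end{equation}
so all the times above are non-negative. Let $S$ be the set of the $s$ which have these two properties, but for which the conclusion fails. We show that $\Leb(S) \to 0$ as $R \to +\infty$, uniformly in $T$.

\medskip
\textsc{Step 1: A locally constant rational subspace.}
\smallskip

Let $s \in S$. For each $j$, let $c_j$ satisfy~\eqref{eq:Resonance}. On $X_{U,s}$ we have $|c_j^y| \geq R_j^{2-\delta}$ and, by~\eqref{eq:Forni}, $\|c_j^\perp\| \leq R_j^{1+\delta}R_j^{1-3\delta}$. Hence, on $X_{U,s}$,
\begin{equation}
\label{eq:Aligned}
\|c_j\| \leq R_j^3, \qquad |c_j^x| \leq 2/K, \qquad \|\de y - c_j/c_j^y\| \leq 2R_j^{-\delta}.
\end{equation}
Let $P_j(s)$ be the real span of the integer classes such that $\|c\| \leq R_j^3$ and $|c^x| \leq 2/K$ on $X_{U,s}$. These $2\gen+1$ subspaces are nested and non-zero, so two consecutive ones coincide. Thus $S$ is covered by the sets
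\[
S_j := \{ s \in S : P_j(s) = P_{j+1}(s) \}, \qquad 0 \leq j<2\gen.
\]

Fix $j<2\gen$, write $u := u_j$, and let $I$ be an interval of length $e^{2u}T^{-2}$ which meets $S_j$. Let $s,s' \in S_j \cap I$. Then $X_{U,s'} = h_\varsigma X_{U,s}$ with $|\varsigma| \leq e^{2u}$. This matrix preserves $c^x$, and changes norms by a factor at most $2e^{2u} \leq (R_{j+1}/R_j)^3$. So $P_j(s') \subset P_{j+1}(s) = P_j(s)$. By symmetry, $P_j(s)$ is a fixed subspace $P$ for $s \in S_j \cap I$.

\medskip
\textsc{Step 2: An exponentially contracted multivector.}
\smallskip

Let $k := \dim P$, and let $w \in \bigwedge^k H$ be the exterior product of a basis of $P \cap H^1(X,\Z)$. Pick $s_0 \in S_j \cap I$, and let $(x',y')$ be the coordinates of $Y' := X_{U-u,s_0}$. In the exterior algebra of $H$, write
\[
w = w_0 + \de y' \wedge w_1 + \de x' \wedge w_2 + \de x' \wedge \de y' \wedge w_3, \qquad w_i \in \textstyle\bigwedge H^\perp.
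\]
By Lemma~\ref{lem:Geometry}(d), one of the $w_i$ has norm at least $1/(CQ^C)$ on $Y'$.

Let $s \in S_j \cap I$. Then $X_{U,s} = a_uh_\varsigma Y'$ with $\varsigma = (s-s_0)/|I| \in [-1,1]$. On $X_{U,s}$, where all norms are now taken, the orthogonal decomposition of $w$ is
\[
w = w_0 + e^u \de y \wedge (w_1+\varsigma w_2) + e^{-u} \de x \wedge w_2 + \de x \wedge \de y \wedge w_3.
\]
The product of $k$ independent classes among those defining $P_j(s)$ is a non-zero integer multiple of $w$. Hence $\|w\| \leq R_j^{6\gen} = e^{u/2}$, and the terms containing $\de x$ have norm at most $Ce^{u/2}/K \leq Ce^{-3u/2}$. It follows that $w_2$, $w_3$, and then $w_1$, have norm at most $Ce^{-u/2}$. Finally $c_{j+1} \in P$, so $c_{j+1} \wedge w = 0$. By~\eqref{eq:Aligned} and~\eqref{eq:Parameters},
\[
\|w_0\| \leq \|\de y \wedge w\| \leq 2R_{j+1}^{-\delta}\|w\| \leq 2e^{-u/2}.
\]

For large $R$, one fixed $w_i$ is therefore contracted by a factor at least $e^{u/3}$ from $Y'$ to $X_{U,s}$, for every $s \in S_j \cap I$. By Lemma~\ref{lem:NoContraction}, $\Leb(S_j \cap I) \leq Ce^{-u/C}|I|$. Summing over $I$ and $j$ gives $\Leb(S) \leq CR^{-1/C}$.
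\end{proof}

\section{Mixing in measure}
\label{sec:Mixing}

\subsection{An uncertainty principle}

Given an integer $B \geq 2$, the \emph{cells of level $j$} are the intervals $[kB^{-j},(k+1)B^{-j}) \subset [0,1)$.

\begin{lemma}
\label{lem:Uncertainty}
Let $\alpha,\kappa,\eps \in (0,1)$, and let $B \geq 12^{2/\alpha}$ be an integer. The following holds for all $N$ large enough in terms of these four parameters. Let $\sigma$ and $m$ be measures of mass at most $1$, on $\R$ and on $[0,1)$ respectively. Assume that $m$ gives mass at most $B^{-\alpha N}$ to each cell of level $N$. Then, for every measurable function $z$ with $|z| \leq 1$,
\[
\int \left| \int z(y) e^{i\lambda y} \dd m(y) \right| \dd\sigma(\lambda) \leq 2\eps + \frac{4}{\alpha N} \sum_{j=0}^{N-1} \Conc(\sigma;\kappa,B^j).
\]
\end{lemma}

\begin{proof}
Let $Z_j(\lambda,y)$ be the $m$-average of $z(\cdot)e^{i\lambda\cdot}$ on the cell of level $j$ containing $y$. For each $\lambda$, this is a martingale bounded by $1$. Stop it as soon as its modulus is at most $\eps$. This shows that the left-hand side is at most $\eps + (\sigma \otimes m)(E)$, where
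\[
E := \{ (\lambda,y) : |Z_j(\lambda,y)|>\eps \text{ for all } j<N \}.
\]

In each cell, select a child of maximal mass. Say that $y$ \emph{branches at level $j$} if its cell of level $j+1$ is neither the selected child of its cell of level $j$, nor adjacent to that child. The points which branch at fewer than $\alpha N/2$ levels $j<N$ lie in at most $2^N3^NB^{\alpha N/2}$ cells of level $N$. Their mass is at most $(6B^{-\alpha/2})^N \leq 2^{-N}$. By Markov's inequality, the points $\lambda$ which are $(\kappa,B^j)$-concentrated for more than $\alpha N/4$ levels $j<N$ have mass at most $\frac{4}{\alpha N}\sum_j \Conc(\sigma;\kappa,B^j)$.

Let $E_j$ be the set of the $(\lambda,y) \in E$ such that $y$ branches at level $j$ and $\lambda$ is not $(\kappa,B^j)$-concentrated. Each remaining point of $E$ lies in at least $\alpha N/4$ of the sets $E_j$. It is thus enough to bound $\sum_{j<N} (\sigma \otimes m)(E_j)$ in terms of $B$, $\kappa$ and $\eps$ only.

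\smallskip
Given $(\lambda,y) \in E_j$, draw $\lambda'$ according to $\sigma$ conditioned on $\{\kappa B^j \leq |\lambda'-\lambda| \leq B^j\}$. Independently, draw $y'$ according to $m$ conditioned on the selected child of the cell of level $j$ of $y$. Then
\[
\kappa/B \leq |\lambda-\lambda'|\,|y-y'| \leq 1.
\]
The second operation sends $m$ to a measure bounded by $Bm$. The first sends the restriction of $\sigma$ to non-concentrated points to a measure bounded by $2\sigma/\kappa$. Indeed, for all $\lambda'$ and $\rho$,
\[
\int_{[\lambda'-\rho,\lambda'+\rho]} \frac{\de\sigma(\lambda)}{\sigma([\lambda-\rho,\lambda+\rho])} \leq 2,
\]
as one sees by cutting the domain at $\lambda'$.

Fix an integer $\ell$ with $B^{-\ell} \leq \eps\kappa/(8B)$, and put $\Delta_j := |Z_{j+\ell}-Z_j|$. Since $|\lambda-\lambda'| \leq B^j$,
\[
|Z_{j+\ell}(\lambda',y) - e^{i(\lambda'-\lambda)y} Z_{j+\ell}(\lambda,y)| \leq B^{-\ell},
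\]
and likewise at $y'$. Replace $Z_{j+\ell}$ by $Z_j$ in these two inequalities, and note that $Z_j(\cdot,y) = Z_j(\cdot,y')$. Taking the difference, we find
\[
|Z_j(\lambda,y)|\, |e^{i(\lambda'-\lambda)(y-y')}-1| \leq 2B^{-\ell} + \Delta_j(\lambda,y) + \Delta_j(\lambda',y) + \Delta_j(\lambda,y') + \Delta_j(\lambda',y').
\]
The left-hand side is at least $\eps\kappa/(2B)$, so the last four terms add up to at least $\eps\kappa/(4B)$. We square and integrate:
\[
\left( \frac{\eps\kappa}{4B} \right)^2 (\sigma \otimes m)(E_j) \leq \frac{32B}{\kappa} \iint \Delta_j^2 \dd m \dd\sigma.
\]
Martingale increments are orthogonal, so $\sum_j \iint \Delta_j^2 \dd m \dd\sigma \leq \ell$. This is the required bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Mixing}}

There is nothing to prove in genus one, so we keep the assumption $\gen \geq 2$.

\medskip
\textsc{Step 1: Reductions.}
\smallskip

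Lipschitz functions are dense in $\Lbb^2_\perp(X)$. Indeed, a basis of $\Xi(X)$ defines a map $\varpi$ from $X$ to a torus of dimension at most $2$. It is affine in charts, with surjective differential, and sends the area to the Haar measure. The projection of a Lipschitz function $G$ on the span of the $\chi_\xi$ is its conditional expectation $G_0 \circ \varpi$. Integrating by parts against the $\chi_\xi$ shows that the derivative of $G_0$ along $\de\varpi(w)$ is the conditional expectation of $\partial_wG$. So $G_0$ is Lipschitz, and so is $G - G_0 \circ \varpi$.

We may thus assume that $f$ and $f'$ are $1$-Lipschitz and bounded by $1$. Splitting $\nu$ in four and rotating $X$, we may assume that $\nu$ is carried by the vectors $r\,(s,1)$ with $|s| \leq 1$ and $r>0$. The law of $s$ is absolutely continuous. Using the conditional quantiles of $r$ given $s$, we write $\nu$ as an average of measures carried by graphs $r = r(s)$, all with the same law for $s$. By dominated convergence and Lusin's theorem, it is enough to prove that, for each continuous function $r : [-2,2] \to (0,+\infty)$,
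\begin{equation}
\label{eq:Goal}
\lim_{T \to +\infty} \int_{-1}^1 |\Cor_T(s)| \dd s = 0, \qquad \text{where } \Cor_T(s) := \langle f \circ \phi_{Tr(s)(s,1)}, f' \rangle.
\end{equation}

\medskip
\textsc{Step 2: Choice of the parameters.}
\smallskip

Fix $\eps \in (0,1)$. Let $\delta$ and $A$ be given by Proposition~\ref{prop:Diophantine}. Put $\alpha := \delta/(2A^{2\gen})$, and fix an integer $B \geq 12^{2/\alpha}$. By~\eqref{eq:Recurrence}, choose $Q$ such that, for each $u \geq 0$, the $s \in [-1,1]$ with $V(X_{u,s})>Q$ have measure at most $\eps/(2\gen+1)$.

By compactness, there is $\eta \in (0,1)$ with the following property. Each $Y \in \Kcal_Q$ contains at most $\eta^{-2}$ disjoint open rectangles, with horizontal and vertical sides of lengths between $2\eta$ and $1$, whose cores have total area at least $1-\eps$. The \emph{core} of a rectangle is the set of its points at distance more than $\eta$ from the boundary.

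Put $\eps' := (\eps\eta^3)^2$. Let $\kappa$ be given by Proposition~\ref{prop:Spectral} for the tolerance $\alpha\eps\eps'/(16\gen+8)$. Take $N$ large; in particular, Lemma~\ref{lem:Uncertainty} must apply with $(\alpha,\kappa,\eps',B)$. Define $R$ by $K = R_{2\gen} = B^N$, so that $R^{-\delta/2} = B^{-\alpha N}$. Finally, take $T$ large in terms of all these parameters.

Say that $s_0 \in [-1,1]$ is \emph{good} if, for some $j \leq 2\gen$, the surface $Y := X_{u,s_0}$ with $u := \log(T/R_j)$ has the following properties:
\begin{enumerate}[(a)]
\item $V(Y) \leq Q$;
\item no integer class satisfies~\eqref{eq:Resonance} on $Y$;
\item $\frac{4}{\alpha N} \sum_{k<N} \Conc(\sigma_Y;\kappa,B^k) \leq \eps'$.
\end{enumerate}
By Propositions~\ref{prop:Spectral} and~\ref{prop:Diophantine} and Markov's inequality, the points which are not good have measure at most $3\eps$.

\medskip
\textsc{Step 3: From directions to heights.}
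\smallskip

Let $s_0$ be good, with $j$, $u$ and $Y$ as above. From now on we work on $Y$. For $\varsigma \in [-1,1]$, put $s := s_0+e^{-2u}\varsigma$. The map which appears in $\Cor_T(s)$ becomes $\Psi_\varsigma := \phi_{R_jr(s)(\varsigma,1)}$. Choose $z(\varsigma)$ of modulus one with $z(\varsigma)\Cor_T(s) = |\Cor_T(s)|$. The flow $(\phi_{t(\varsigma,1)})$ preserves the area and commutes with $\Psi_\varsigma$, so
\[
\int_{-1}^1 |\Cor_T(s)| \dd\varsigma = \frac{1}{\eta} \int_0^\eta \int_Y \int_{-1}^1 z(\varsigma)\, f(\phi_{t(\varsigma,1)}\Psi_\varsigma p)\, \overline{f'(\phi_{t(\varsigma,1)}p)} \dd\varsigma \dd p \dd t.
\]
Up to an error of $4\eps$, we may restrict this integral to the pairs $(p,\varsigma)$ such that $p$ and $\Psi_\varsigma p$ both lie in cores.

Identify one of the rectangles $\Rcal$ with $(0,l) \times (0,l')$. Let $E_{p,\Rcal}$ be the set of the $\varsigma$ such that $\Psi_\varsigma p$ lies in its core, and let $y(\varsigma) \in (0,1)$ be the height of that point. The horizontal derivatives of $f$ and $f'$ are at most $e^{-u}$. Up to errors of $e^{-u}$, we may therefore replace $f'(\phi_{t(\varsigma,1)}p)$ by $f'(\phi_{(0,t)}p)$, which does not depend on $\varsigma$, and $f(\phi_{t(\varsigma,1)}\Psi_\varsigma p)$ by
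\[
\frac{1}{l} \int_0^l (f \circ \phi_{(0,y(\varsigma))})(x,t) \dd x.
\]
Apply the Cauchy--Schwarz inequality on $(0,l) \times (0,\eta)$, and sum over the rectangles:
\begin{equation}
\label{eq:Heights}
\int_{-1}^1 |\Cor_T(s)| \dd\varsigma \leq 4\eps + Ce^{-u} + \eta^{-3} \sup_{p,\Rcal} \left\| \int_{E_{p,\Rcal}} z(\varsigma)\, f \circ \phi_{(0,y(\varsigma))} \dd\varsigma \right\|.
\end{equation}

\medskip
\textsc{Step 4: Conclusion.}
\smallskip

Fix $p$ and $\Rcal$. Let $m$ be the image under $y$ of the measure $\de\varsigma/2$ on $E_{p,\Rcal}$. Suppose that $\varsigma,\varsigma' \in E_{p,\Rcal}$ satisfy $|y(\varsigma)-y(\varsigma')| \leq 1/K$. Go from $p$ to $\Psi_\varsigma p$, then to $\Psi_{\varsigma'}p$ inside $\Rcal$, and then back to $p$ along the second trajectory. Let $c$ be the Poincar\'e dual of this closed curve. Up to sign, $c^x$ and $c^y$ are its vertical and horizontal periods. For large $T$, by uniform continuity of $r$,
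\[
|c^x| \leq 1/K + R_j|r(s)-r(s')| \leq 2/K, \qquad |c^y| \geq (\min r) R_j |\varsigma-\varsigma'| - 2.
\]
The curve has length $O(R_j)$. For large $N$, Lemma~\ref{lem:Geometry}(c) gives $\|c\|_Y \leq R_j^{1+\delta}$. By property~(b), we must have $|c^y| < R_j^{1-\delta}$. For large $N$, this forces $|\varsigma-\varsigma'| \leq R_j^{-\delta/2} \leq B^{-\alpha N}$.

So $m$ gives mass at most $B^{-\alpha N}$ to each cell of level $N$. Let $\tilde{z}$ be the conditional expectation of $z$ given $y$. By the spectral theorem, Lemma~\ref{lem:Uncertainty} and property~(c), the square of the norm in~\eqref{eq:Heights} is
\[
4\int \left| \int \tilde{z}(y) e^{i\lambda y} \dd m(y) \right|^2 \dd\sigma_Y(\lambda) \leq 12\eps'.
\]
For large $T$, the right-hand side of~\eqref{eq:Heights} is thus at most $10\eps$.

Each good point is therefore the centre of an open interval, contained in $[-2,2]$, on which the mean of $|\Cor_T|$ is at most $5\eps$. Any compact subset of the union of these intervals is covered by finitely many of them, with multiplicity at most $2$. So the integral of $|\Cor_T|$ on this union is at most $40\eps$. Since $|\Cor_T| \leq 1$, we get $\int_{-1}^1 |\Cor_T| \leq 43\eps$ for all large $T$. This proves~\eqref{eq:Goal}, and the theorem. \qed

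\section{Systems without Keplerian shear}
\label{sec:Without}

Theorem~\ref{thm:Main} needs some hypothesis on the directions. Let $F = X$ with $\Xi(X) = \{0\}$, so that~\eqref{eq:Rajchman} holds trivially. Let $M$ be a point, and $v$ an ergodic direction. Keplerian shear would then be mixing, which is excluded by~\cite{Katok}.

Condition~\eqref{eq:Rajchman} is also a real restriction in higher genus. Take $M = [0,1]$ with the Lebesgue measure, and $v(s) = (s,1)$, so that wavefronts are straight. Condition~\eqref{eq:Rajchman} fails exactly when $\Xi(X)$ contains a non-zero vertical vector, that is, when the periods of $\de y$ are commensurable. This system thus lacks Keplerian shear on every square-tiled surface, and exhibits it as soon as two periods of $\de y$ have an irrational ratio.

\end{document}
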